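\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\title[Rationality of $M_7$ in characteristic two]
{Rationality of the moduli space of curves of genus 7 in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GO}{\operatorname{GO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oc}{\mathbb{O}}
\renewcommand{\P}{\mathbb{P}}
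\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fsl}{\mathfrak{sl}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the moduli space of curves of genus 7 is rational over every field of characteristic two.
To this end, we identify it birationally with the quotient by $G_2$ of an explicit cubic hypersurface in $\P^{33}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

It is a classical problem to decide whether a general curve of genus $g$ can be written down, in exactly one way, in terms of $3g-3$ free parameters. In other words, one asks whether the moduli space $M_g$ is rational.
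Over the complex numbers, the answer is affirmative for $g \leq 6$. This is due to Igusa for $g=2$ \cite{Igu60}, to Katsylo for $g=3, 5$ \cite{Kat96}, \cite{Kat91}, and to Shepherd-Barron for $g=4, 6$ \cite{SB87}, \cite{SB89}.
It is negative for $g \geq 24$, where $M_g$ is of general type \cite{HM82}, \cite{EH87}.
Although $M_g$ is unirational for $g \leq 14$ \cite{Ver05}, rationality is a long-standing question already for $g=7$ (cf.\ \cite{Ver13}).

Mukai proved that a general curve of genus $7$ is a linear section of the spinor tenfold $\Sigma \subset \P^{15}$, so that $M_7$ is birational to the quotient of $\Gr(7, 16)$ by $\Spin_{10}$ \cite{Muk95}.
From this description, it has recently been deduced that $M_7$ is stably rational over the complex numbers \cite[Theorem 3.2]{SR26}.
As far as we know, the rationality of $M_7$ itself has been open over every field.
In this paper we settle the problem in characteristic two.

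\begin{thm}[Theorem \ref{t main}]\label{intro main}
The coarse moduli space $M_7$ of smooth curves of genus $7$ is rational over $\F_2$, and hence over every field of characteristic two.
\end{thm}

The proof passes through a new birational model of $M_7$.
In characteristic two, the group $G_2$ has a six-dimensional representation $E$ with an invariant symplectic form $\omega$.
For $g \in \End(E)$, we define an alternating form $\kappa_g$ on $E$ and a scalar $h(g)$ by
\[
\kappa_g(x, x') := \omega(gx, x') + \omega(x, gx'), \qquad
h(g) := \omega \wedge g^*\omega \wedge \kappa_g \in \wedge^6 E^* \simeq k.
\]
Then $h$ induces a cubic form on the $34$-dimensional space $\fp := \fsl(E)/k \cdot \id$.

\begin{thm}[Theorem \ref{t cubic}]\label{intro cubic}
Over an algebraically closed field $k$ of characteristic two, $M_7$ is birational to the quotient of the cubic hypersurface $\{h=0\} \subset \P(\fp) = \P^{33}$ by $G_2$.
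\end{thm}

\begin{rem}
We do not settle the problem in any other characteristic.
Our starting point is a nonzero $\Spin_{10}$-equivariant map $\wedge^7 S \to S^*$, where $S$ is a half-spin representation.
No such map exists in characteristic zero, where $\wedge^7 S$ is the sum of two irreducible representations of dimensions $8800$ and $2640$ \cite[Section 3.2]{Swi26}.
\end{rem}

\subsection{Applications}

Theorem \ref{intro main} provides a parametrisation of genus $7$ curves without repetition, valid over all fields of characteristic two at once.

\begin{cor}\label{intro family}
There exist a dense open subset $M^{\circ} \subset M_{7, \F_2}$, an open subset $B \subset \mathbb A^{18}_{\F_2}$, and a family $\mathcal C \to B$ of smooth curves of genus $7$ with the following property.
If $K$ is a field of characteristic two and $C$ is a curve over $K$ whose moduli point lies in $M^{\circ}$, then $C \simeq \mathcal C_b$ over $K$ for a unique $b \in B(K)$.
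\end{cor}

The smooth three-dimensional linear sections of $\Sigma$ are prime Fano threefolds of genus $7$ (see \cite[Section 8]{KT26} for these threefolds in positive characteristic).
Their parameter space modulo $\Spin_{10}$ is rational as well.

\begin{cor}\label{intro Fano}
Over an algebraically closed field $k$ of characteristic two, the field $k(\Gr(9, S))^{\Spin_{10}}$ is purely transcendental over $k$.
\end{cor}

\subsection{Overview of the proof of Theorem \ref{intro main}}

We use the slice method and the no-name lemma, which are standard tools for such problems (cf.\ \cite{Dol87}).
The difficulty is to find a covariant of a general $7$-dimensional subspace $W \subset S$ whose fibres can be controlled.
The argument has four parts.

\medskip

(A) We construct an invariant alternating $8$-form $\Phi$ on $S$ (Section \ref{s form}).
Contracting $\Phi$ with $W$ gives a canonical hyperplane $H \supset W$.

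\medskip

(B) Write $S = \Oc \oplus \Oc$, where $\Oc$ is the split octonion algebra.
Once $H$ is put into standard position, $W$ is the graph of a linear map from the traceless octonions to $\Oc$.
Two further covariants reduce the group to $G_2$, up to scalars, and $W$ determines an element $g \in \fsl(E)$.
The stabilisers that appear here are familiar from the classification of spinors \cite{Igu70}, \cite{GG17}.

\medskip

(C) The requirement that $H$ be the canonical hyperplane of $W$ amounts to eight cubic equations.
One of them is $h(g)=0$.
The key observation is that, once the class of $g$ in $\fp$ is fixed, the other seven are \emph{linear} in the seven remaining coordinates.
This gives Theorem \ref{intro cubic} (Section \ref{s reduction}).

\medskip

(D) Diagonalising $\kappa_g$ reduces $G_2$ to the normaliser of a maximal torus.
After this, $h$ has degree one in a suitable invariant direction, and the rationality follows (Section \ref{s rational}).

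\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item Unless stated otherwise, the base field $k$ is algebraically closed of characteristic two.
\item $\Gr(r, S)$ parametrises the $r$-dimensional subspaces of a vector space $S$, and $\P(S) := \Gr(1, S)$.
\item An exterior algebra over $k$ is commutative, and its homogeneous elements of positive degree have square zero. We often omit the symbol $\wedge$. The value of an alternating form does not depend on the order of its arguments.
\item Set $[n] := \{1, \dots, n\}$. When the letters $i, j, l$ appear together in a formula, it is understood that $\{i, j, l\} = [3]$.
\item Let $H$ be a smooth affine algebraic group acting on a nonempty reduced scheme $Z$ of finite type over $k$. We call $Z$ \emph{primitive} if $H(k)$ permutes its irreducible components transitively. In this case, every nonempty $H$-stable open subset is dense, and the invariant rational functions form a field $k(Z)^H$.
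\end{enumerate}

\subsection{Slices}

We need the slice method in a form that takes care of separability.

\begin{lem}\label{l slice}
Let $Z$ be a primitive $H$-scheme and let $\pi : Z \to D$ be an equivariant morphism to a smooth irreducible $H$-variety.
Take $d \in \pi(Z(k))$ and assume that $\Lie(H) \to T_dD$ is surjective.
Then the stabiliser $H_d$ is smooth of dimension $\dim H - \dim D$, the fibre $Z_d$ is a primitive $H_d$-scheme, and restriction gives an isomorphism $k(Z)^H \simeq k(Z_d)^{H_d}$.
\end{lem}

\begin{proof}
The orbit map $H \to D$ is smooth. Hence $H_d$ is smooth, and the orbit of $d$ is open and isomorphic to $H/H_d$.
Its inverse image $Z'$ is dense in $Z$, and $H \times Z_d \to Z'$ is an $H_d$-torsor.
Thus $Z_d$ is reduced and $Z' \simeq H \times^{H_d} Z_d$, which implies the assertions.
\end{proof}

\subsection{Spinors}\label{ss spinors}

Let $\Lambda$ be the vector space with basis $\{s_I\}_{I \subset [5]}$.
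Let $\alpha_i$ (resp.\ $\beta_i$) be the operator on $\Lambda$ which adds $i$ to $I$ (resp.\ removes $i$ from $I$) when this is possible, and kills $s_I$ otherwise.
The span $V$ of these ten operators carries the split quadratic form $\sigma$ defined by $v^2 = \sigma(v) \id$.
Let $\mathcal P$ be the set of subsets of $[5]$ of even cardinality. It is a four-dimensional $\F_2$-vector space under symmetric difference.
The half-spin representation is
\[
S := \bigoplus_{I \in \mathcal P} k s_I,
\]
and we denote its coordinates by $z_I$.
The $40$ operators $\alpha_i\alpha_j, \alpha_i\beta_j, \beta_i\beta_j$ with $i \neq j$ are called the \emph{root operators}.

Let $G \subset \GL(S)$ be the image of $\Spin(V) \times \Gm$, where $\Gm$ acts by scalars.
It is a connected reductive group of dimension $46$. It is generated by the root subgroups $\{1 + tX\}_{t \in k}$, where $X$ is a root operator, and by the torus $T_G$ of transformations $s_I \mapsto t_0 (\prod_{i \in I} t_i) s_I$.
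In particular, $G$ is stable under transposition.
Let $\GO^+(V)$ be the identity component of the similitude group of $\sigma$, which is smooth of dimension $46$.

The following standard facts hold in every characteristic; see \cite{Che54}, \cite{Muk95}, and \cite[Chapter 3]{BK05}.
\begin{enumerate}
\item[(S1)] There is a quadratic map $q : S \to V$, equivariant for a surjective homomorphism $G \to \GO^+(V)$, such that $\sigma(q(s))=0$ and $q(s)s=0$.
Its ten components are the quadrics $\sum z_Iz_J$, where the sum runs over the four unordered pairs with $I + J = [5] \setminus \{i\}$ and $i \in I$, or over the four such pairs with $i \notin I$.
\item[(S2)] If $v \in V$ is nonzero and isotropic, then $S_v := \{ s \in S \mid vs=0\}$ has dimension $8$, and $q(S_v) \subset kv$.
\item[(S3)] The components of $q$ generate the homogeneous ideal of the spinor tenfold $\Sigma \subset \P(S)$. It is smooth and arithmetically Cohen--Macaulay of degree $12$, with $\omega_{\Sigma} \simeq \MO_{\Sigma}(-8)$.
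\item[(S4)] For $[s] \in \Sigma$, the space $V_s := \{ v \in V \mid vs=0\}$ is the image of the differential $dq_s$. The map $[s] \mapsto V_s$ embeds $\Sigma$ into $\Gr(5, V)$ as one of the two families of maximal isotropic subspaces.
\end{enumerate}

\subsection{Octonions}\label{ss octonions}

Let $\Oc$ be the split octonion algebra, in the form of Zorn's vector matrices.
It has a basis $e_0, \dots, e_3, e_{\bar 0}, \dots, e_{\bar 3}$. The nonzero products of basis vectors are
\[
e_0e_0 = e_0, \quad e_0 e_{\bar i} = e_{\bar i}, \quad e_ie_0 = e_i, \quad e_ie_j = e_{\bar l}, \quad e_i e_{\bar i} = e_{\bar 0},
\]
together with those obtained by interchanging barred and unbarred indices.
The unit is $1 = e_0 + e_{\bar 0}$, and we regard $k$ as a subspace of $\Oc$.
The norm is $N(x) = \sum_{a=0}^3 x_ax_{\bar a}$. Its polar form $\langle\ ,\ \rangle$ is alternating, so that $\Oc_0 := 1^{\perp}$ contains $1$.
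Set
\[
\mathcal I := \{1, 2, 3, \bar 1, \bar 2, \bar 3\}, \qquad E := \bigoplus_{\mu \in \mathcal I} ke_{\mu} \simeq \Oc_0/k, \qquad \omega := \langle\ ,\ \rangle|_E.
\]
The group $G_2 = \Aut(\Oc)$ is connected and simple of dimension $14$ \cite[Chapter 2]{SV00}. It acts on $(E, \omega)$ through $E \simeq \Oc_0/k$.
A maximal torus $T \subset G_2$ consists of the maps which fix $e_0, e_{\bar 0}$ and satisfy
\[
e_i \mapsto t_ie_i, \qquad e_{\bar i} \mapsto t_i^{-1}e_{\bar i}, \qquad t_1t_2t_3=1.
\]
The roots are $t_i^{\pm 1}$ and $t_i/t_j$.
The permutations of $[3]$ and the involution $\iota : e_{\mu} \mapsto e_{\bar\mu}$ generate a subgroup $\Gamma \simeq \mathfrak S_3 \times \mathbb Z/2$ of $G_2$, and the normaliser of $T$ is $T \rtimes \Gamma$.

We identify $S$ with $\Oc \oplus \Oc$ by
\begin{align*}
(e_0, 0) &= s_{\emptyset}, & (e_{\bar 0}, 0) &= s_{1234}, & (e_i, 0) &= s_{i4}, & (e_{\bar i}, 0) &= s_{jl},\\
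(0, e_0) &= s_{45}, & (0, e_{\bar 0}) &= s_{1235}, & (0, e_i) &= s_{i5}, & (0, e_{\bar i}) &= s_{jl45},
\end{align*}
and we write $x_{\mu}, y_{\mu}$ for the coordinates of $(x, y) \in S$.
Then $N(x)$ and $N(y)$ are two of the components of $q$. Acting on both summands, $T$ is a subtorus of $T_G$.

The operators $\alpha_5\alpha_4, \alpha_5\beta_4, \alpha_5\alpha_i, \alpha_5\beta_i$ are the maps $(x, y) \mapsto (0, ux)$ for $u = e_0, e_{\bar 0}, e_i, e_{\bar i}$, respectively.
Hence the reduced stabiliser of $0 \oplus \Oc$ in $G$ is the maximal parabolic subgroup $R \rtimes L$, where
\[
R := \{ \tau_u : (x, y) \mapsto (x, y+ux) \mid u \in \Oc\}
\]
and $L$ is generated by $T_G$ and the root subgroups with indices in $[4]$.
An element of $L$ is a pair $(\varphi_1, \varphi_2)$ of similitudes of $(\Oc, N)$.
Since it normalises $R$, there is a linear map $\varphi_3$ such that
\begin{equation}\label{e triality}
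\varphi_2(ux) = \varphi_3(u)\varphi_1(x) \qquad \text{for all } u, x \in \Oc.
\end{equation}

\subsection{Mukai's model}

By (S3) and Bertini's theorem, $C_W := \Sigma \cap \P(W)$ is a smooth canonical curve of genus $7$ for general $W \in \Gr(7, S)$. Moreover, the components of $q|_W$ form a basis of the quadrics containing $C_W$.
The results of this subsection are essentially due to Mukai \cite{Muk95}.
We include proofs because we need the separability of $W \mapsto C_W$ in characteristic two.

\begin{lem}\label{l relation}
For general $W \in \Gr(7, S)$, every quadratic form on $V$ which vanishes on $q(W)$ is a multiple of $\sigma$.
\end{lem}

\begin{proof}
Let $X := \{\sigma =0\} \subset \P(V)$, and let $\mathcal E$ be the spinor bundle on $X$ with fibres $S/S_v$.
It has rank $8$ and determinant $\MO_X(4)$, and Clifford multiplication embeds it into $\Lambda \otimes \MO_X(1)$.
The scheme
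\[
\widetilde D := \{ ([v], [s]) \in X \times \P(W) \mid vs=0\}
\]
is the zero scheme of a section of a bundle of rank $8$ on a $14$-fold, so all its components have dimension at least $6$.
By (S1) and (S2), its fibre over $[s] \notin C_W$ is the reduced point $[q(s)]$. Its fibre over $[s] \in C_W$ is $\P^4$.
Thus $\widetilde D$ is irreducible of dimension $6$ and generically reduced.

The degeneracy scheme $D$ of $W \otimes \MO_X \to \mathcal E$ is supported on the image of $\widetilde D$, and hence has the expected codimension two.
Therefore $D$ is Cohen--Macaulay, and we have the Hilbert--Burch resolution
\[
0 \to W \otimes \MO_X \to \mathcal E \to I_D(4) \to 0.
\]
The fibres of $\widetilde D \to D$ are linear spaces and $\dim \widetilde D = \dim D$. So the corank is generically one along $D$, and $\widetilde D \to D$ is an isomorphism of schemes over the corank one locus.
It follows that $D$ is reduced and equal to the closure of $q(\P(W) \setminus C_W)$.
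Finally, $H^0(\mathcal E(-2)) = H^1(\MO_X(-2))=0$ gives $H^0(I_D(2))=0$.
\end{proof}

\begin{prop}\label{p Mukai}
The map $W \mapsto C_W$ induces an isomorphism $k(M_7) \simeq k(\Gr(7, S))^G$.
\end{prop}

\begin{proof}
Let $\Omega \subset \Gr(7, S)$ be the dense $G$-stable open subset over which $C_W$ is a smooth curve and the conclusion of Lemma \ref{l relation} holds.

Take $W, W' \in \Omega$ with $C_W \simeq C_{W'}$.
As the curves are canonically embedded, the isomorphism is induced by a linear isomorphism $j : W \to W'$.
Comparing the quadrics through the two curves, we find $A \in \GL(V)$ such that $q \circ j = A \circ q$ on $W$.
Then $\sigma \circ A$ vanishes on $q(W)$, and hence $A$ is a similitude.
For $[s] \in C_W$, we have $dq_s(W) = V_s$ by (S4) and the smoothness of $C_W$.
Differentiating $q \circ j = A \circ q$, we get $V_{j(s)} = A V_s$.
Thus $A$ carries $C_W$ to $C_{W'}$ inside $\Gr(5, V)$.
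In particular, $A$ preserves the family $\Sigma$, so that it lies in $\GO^+(V)$ and comes from $G$.
Since $C_W$ spans $\P(W)$, the nonempty fibres of $\Omega \to M_7$ are exactly the $G$-orbits.

The same argument applies over $k[\varepsilon]/(\varepsilon^2)$, taking for $W$ the constant family and for $W'$ a first-order deformation which induces the trivial deformation of $C_W$. Here we may take $j$ and $A$ to be the identity modulo $\varepsilon$.
The group $\GO^+(V)/\Gm$ acts on $\Sigma$, and hence on $\P(S)$ and $\Omega$. We conclude that the kernel of the Kodaira--Spencer map
\[
T_W\Omega \to H^1(C_W, T_{C_W})
\]
lies in the image of $\Lie(\GO^+(V)/\Gm)$, which has dimension at most $45$.
As $63-45 = 18$, the Kodaira--Spencer map is surjective.

Now $M_7$ is irreducible \cite{DM69}, and a general curve of genus $7$ has no nontrivial automorphism \cite{Poo00}. Hence $\Omega \to M_7$ is dominant and separable.
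An invariant rational function is constant on the general fibres, so it is purely inseparable over $k(M_7)$. By separability, it belongs to $k(M_7)$.
\end{proof}

\section{An invariant alternating form}\label{s form}

\subsection{Construction}

\begin{dfn}\label{d Phi}
A subset $A \subset \mathcal P$ is \emph{balanced} if $|A|=8$ and each $i \in [5]$ belongs to exactly four members of $A$.
We set
\[
\Phi := \sum_A \bigwedge_{I \in A} z_I \in \wedge^8 S^*,
\]
where $A$ runs over the balanced subsets which are not affine hyperplanes of $\mathcal P \simeq \F_2^4$.
\end{dfn}

\begin{prop}\label{p invariant}
The form $\Phi$ is fixed by every root subgroup and by $T$, and the line $k\Phi$ is stable under $G$.
\end{prop}

\begin{proof}
The pullback by an element of $T_G$ multiplies every monomial of $\Phi$ by $t_0^8(t_1 \cdots t_5)^4$. This character is trivial on $T$.
It remains to treat the root subgroups.
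The translations of $\mathcal P$ and the permutations of $[5]$ act on $S$ by permuting the basis. They fix $\Phi$ and permute the root operators transitively.
So it suffices to consider $1+t\alpha_4\beta_5$.

Over a subset $J \subset [3]$ lie two members of $\mathcal P$. These are $J4$ and $J5$ if $|J|$ is odd, and $J$ and $J45$ if $|J|$ is even.
Let $J_1, \dots, J_4$ be the odd subsets, and put $u_m := z_{J_m4}$ and $v_m := z_{J_m5}$.
Our transformation sends $u_m$ to $u_m+tv_m$ and fixes the other coordinates. Hence it fixes
\[
u_mv_m \qquad \text{and} \qquad [m, n] := u_mv_n + v_mu_n.
\]
Let $A$ be a set occurring in $\Phi$. We call $m$ \emph{single} if $A$ contains exactly one of $J_m4$ and $J_m5$.
Since the indices $4$ and $5$ occur equally often in $A$, the two kinds of single indices are equal in number. So there are $0$, $2$, or $4$ single indices.

If there are none, then the monomial of $A$ is fixed.
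If there are two, say $m$ and $n$, then we add the monomials of $A$ and of its image under the transposition $(45)$. The sum is the product of $[m, n]$ with a fixed monomial.

Assume that there are four. Write $A = A' \sqcup A''$, where $A'$ is the part lying over the odd subsets.
Each $i \in [3]$ belongs to two members of $A'$, and hence to two members of $A''$.
This forces $A''$ to have exactly one member over each even subset.
Thus $A$ is the graph of a function $f : \F_2^3 \to \F_2$, where $f(J)=1$ if and only if the member over $J$ contains $4$.
On each of the two parallel planes of odd and even subsets, $f$ takes the value $1$ twice, and so it is a nonconstant affine function there.
The set $A$ is an affine hyperplane if and only if these two affine functions have the same linear part.

Fix $A''$. The six candidates for $A'$ form three pairs according to their linear parts, which correspond to the partitions $12|34$, $13|24$, $14|23$. Exactly one pair is excluded from $\Phi$.
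After renumbering, the excluded partition is $12|34$. The other four monomials add up to $[1, 2][3, 4]$, which is fixed.
\end{proof}

\begin{rem}
The degree of $\Phi$ can be predicted from Frobenius splitting.
In characteristic $p$, Fedder's criterion \cite{Fed83} attaches to the $F$-split variety $\Sigma \subset \P^{15}$ a nonzero form of degree $(16-8)(p-1)$ modulo the $p$-th powers of the variables.
For $p=2$, such a form is an element of $\wedge^8S^*$.
We shall not use this point of view.
\end{rem}

\subsection{Octonionic expression}

For $0 \leq a \leq 3$, set $P_a := x_a \wedge x_{\bar a}$ and $Q_a := y_a \wedge y_{\bar a}$. We also set
\begin{align*}
\Psi' &:= \sum_{i=1}^3 \left( x_0x_iy_{\bar 0}y_{\bar i} + x_0x_{\bar i}y_{\bar j}y_{\bar l} + x_jx_ly_{\bar 0}y_i \right),\\
\Psi &:= \Psi' + \overline{\Psi'} + \sum_{i, j \in [3],\ i \neq j} x_ix_{\bar j}y_{\bar i}y_j \ \in \wedge^4S^*,
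\end{align*}
where $\overline{\Psi'}$ is obtained by interchanging barred and unbarred indices.

\begin{lem}\label{l formula}
We have
\[
\Phi = \Big(\sum_{a=0}^3 P_a\Big)\Big(\sum_{a=0}^3 Q_a\Big)\Big(\Psi + \sum_{a=0}^3 P_aQ_a\Big).
\]
\end{lem}

\begin{proof}
Give $z_I$ the weight in $\{\pm 1\}^4$ whose $i$-th entry is $+1$ if and only if $i \in I$.
The balanced sets correspond to the monomials of weight zero with four $x$-factors and four $y$-factors.
The weights of $x_{\mu}$ and $x_{\bar\mu}$ are opposite, and any other two distinct $x$-coordinates have orthogonal weights. The same is true for $y$.
Hence a product of four $x$-coordinates containing exactly $n$ of the $P_a$ has a weight of squared length $16-8n$.
So a balanced monomial contains equally many $P_a$ and $Q_a$, say $n$ of each.

Assume $n=0$. There are $16$ candidates for the $x$-part. Eight of them have weight $\pm 4\epsilon_i$, where $\epsilon_i$ is a unit vector. The other eight have twice the weight of a $y$-coordinate.
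The symmetric statement holds for the $y$-part.
Thus only the weights $\pm 4\epsilon_i$ can cancel, and $A$ is one of the affine hyperplanes on which $|I \cap \{i, 5\}|$ has fixed parity.
These monomials occur on neither side of the formula.

Assume $n=1$. An affine hyperplane is either equal to or disjoint from its translate by $[4] \in \mathcal P$, so $A$ is not a hyperplane.
The $24$ terms of $\Psi$ have weight zero, and each product $x_{\mu}x_{\nu}$ with $\nu \neq \mu, \bar\mu$ occurs in exactly one of them. The two $y$-factors of such a term are determined by their total weight.
Hence $(\sum P_a)(\sum Q_a)\Psi$ is the sum of all the balanced monomials with $n=1$.

Assume $n=2$, so that the monomial is $P_aP_{a'}Q_bQ_{b'}$.
The labels $0, \dots, 3$ record $I \cap [3]$ modulo complement, that is, they are the elements of $\F_2^2$.
Thus $A$ is a hyperplane if and only if $\{b, b'\}$ is equal or complementary to $\{a, a'\}$.
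The coefficient in $\Phi$ is therefore $|\{a, a'\} \cap \{b, b'\}|$ modulo $2$. This is also the coefficient in $(\sum P_a)(\sum Q_a)(\sum P_aQ_a)$.
\end{proof}

\subsection{The cubic form}

\begin{nota}\label{n cubic}
For $g \in \End(E)$, write $ge_{\nu} = \sum_{\mu} g_{\mu\nu}e_{\mu}$. Define $\kappa_g$ and $h(g) = \omega \wedge g^*\omega \wedge \kappa_g$ as in the introduction, using the basis $P_1P_2P_3$ of $\wedge^6E^*$.
For $t \in k$, we have
\[
\kappa_{g+t} = \kappa_g, \qquad (g+t)^*\omega = g^*\omega + t\kappa_g + t^2\omega.
\]
Since $\omega \wedge \omega = \kappa_g \wedge \kappa_g=0$, we get $h(g+t)=h(g)$.
Thus $h$ defines a $G_2$-invariant cubic form on $\fp = \fsl(E)/k \cdot \id$. Set $Y := \{h=0\} \subset \fp$.

Let $\fq \subset \fp$ be the subspace where the three planes $E_i := ke_i \oplus ke_{\bar i}$ are mutually orthogonal for $\kappa_g$.
It is defined by $g_{\mu\nu} = g_{\bar\nu\bar\mu}$ for all $\mu, \nu$ belonging to different planes.
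We name the remaining entries as follows:
\begin{gather*}
a_i := g_{ii}, \quad \bar a_i := g_{\bar i\bar i}, \quad b_i := g_{i\bar i}, \quad \bar b_i := g_{\bar i i},\\
u_l := g_{\bar i j} = g_{\bar j i}, \quad \bar u_l := g_{i \bar j} = g_{j \bar i}, \quad v_{ij} := g_{ij} = g_{\bar j \bar i}.
\end{gather*}
The six entries $a_i, \bar a_i$ are defined up to a common translation. The functions $c_i := a_i+\bar a_i$ satisfy $c_1+c_2+c_3=0$.
\end{nota}

\begin{lem}\label{l cubic}
With Notation \ref{n cubic}, the following statements hold.
\begin{enumerate}
\item $h(g) = \Phi\big((1, 0), (0, 1), (e_{\mu}, ge_{\mu})_{\mu \in \mathcal I}\big)$ for every $g \in \End(E)$.
\item $h|_{\fq} = \sum_{l=1}^3 c_l\,(a_l\bar a_l + b_l\bar b_l + u_l\bar u_l + v_{ij}v_{ji})$.
\item The cubic form $h$ is irreducible, both on $\fq$ and on $\fp$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\Oc_0 \oplus \Oc_0$ we have $x_0 = x_{\bar 0}$ and $y_0 = y_{\bar 0}$, so that $P_0=Q_0=0$.
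By Lemma \ref{l formula}, the part of the restriction of $\Phi$ which is divisible by $x_0y_0$ equals
\[
x_0y_0\,(P_1+P_2+P_3)(Q_1+Q_2+Q_3)\sum_{\mu \in \mathcal I} x_{\mu}y_{\bar\mu}.
\]
On the graph of $g$, the last three factors become $\omega$, $g^*\omega$, and $\kappa_g$. This proves (1).

On $\fq$ we have $\kappa_g = \sum_i c_iP_i$, and hence $\omega \wedge \kappa_g = \sum_l c_lP_iP_j$.
The coefficient of $P_l$ in $g^*\omega$ is $\Delta_{1l}+\Delta_{2l}+\Delta_{3l}$, where $\Delta_{ml}$ is the determinant of the block $E_l \to E_m$ of $g$.
Now (2) follows from
\[
\Delta_{ll} = a_l\bar a_l+b_l\bar b_l, \qquad \Delta_{ij} = \Delta_{ji} = u_l\bar u_l+v_{ij}v_{ji}, \qquad c_i+c_j=c_l.
\]

By (2), $h|_{\fq}$ has degree one in $b_1$, with coefficient $c_1\bar b_1$. It is divisible neither by $c_1$ nor by $\bar b_1$. Hence it is irreducible.
A factorisation of $h$ on $\fp$ would restrict to one on $\fq$, so (3) follows.
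\end{proof}

\subsection{A test point}

All the open conditions used in the next section will be checked at a single point.

\begin{nota}\label{n test}
Take $\gamma, \eta \in k \setminus \{0, 1\}$ and let $d_1, d_2, d_3$ be the roots of $z^3+\gamma z^2+\gamma\eta z+\eta$.
Then $d_i \neq 0, 1$ and $\sum d_i = \sum d_i^{-1} = \gamma$.
We define a non-scalar element $g_0 \in \fsl(E)$ by
\[
g_0e_i = d_ie_i, \qquad g_0e_{\bar i} = d_i^{-1}e_{\bar i}.
\]
Set $w_{\mu} := (e_{\mu}, g_0e_{\mu})$ for $\mu \in \mathcal I$, and $S^T := (ke_0 \oplus ke_{\bar 0})^{\oplus 2} \subset S$.
\end{nota}

\begin{lem}\label{l test}
With Notation \ref{n test}, the following statements hold.
\begin{enumerate}
\item For $s \in S^T$ and $s' \in S$, we have
\[
\Phi\big(s, s', (w_{\mu})_{\mu \in \mathcal I}\big) = (\gamma^2+1)\,(P_0+Q_0)(s, s').
\]
\item $(\partial h/\partial g_{\mu\mu})(g_0) \neq 0$ for every $\mu \in \mathcal I$, where $h$ is viewed as a function on $\End(E)$.
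\end{enumerate}
\end{lem}

\begin{proof}
The $w_{\mu}$ are eigenvectors of $T$, and the product of their characters is trivial.
Since $T$ fixes $\Phi$, both sides of (1) vanish for $s' \in E \oplus E$. So we may assume $s' \in S^T$.
On the direct sum of $S^T$ and the graph of $g_0$, we have $Q_i=P_i$ for $i \in [3]$, and hence
\[
\Big(\sum_a P_a\Big)\Big(\sum_a Q_a\Big) = (P_0+\omega)(Q_0+\omega) = P_0Q_0+(P_0+Q_0)\omega.
\]
By Lemma \ref{l formula}, the part of $\Phi$ of degree two along $S^T$ is
\[
(P_0+Q_0)\,\omega \sum_{i \neq j} d_i^{-1}d_jP_iP_j = (\gamma^2+1)(P_0+Q_0)P_1P_2P_3.
\]
This proves (1).

For a diagonal matrix with arbitrary entries $a_i, \bar a_i$, we have $h = \sum_l a_l\bar a_l(c_i+c_j)$, where $c_i = a_i+\bar a_i$. Therefore
\[
\partial h/\partial a_l = \bar a_l(c_i+c_j)+a_i\bar a_i+a_j\bar a_j.
\]
At $g_0$, this is $d_l^{-1}(d_l+d_l^{-1}) \neq 0$. The case of $\bar a_l$ is symmetric.
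\end{proof}

\section{Reduction to a cubic hypersurface}\label{s reduction}

\begin{nota}\label{n graph}
For $W \in \Gr(7, S)$, inserting a basis of $W$ into $\Phi$ gives a linear form $\Phi_W \in S^*$. It is well defined up to a nonzero scalar, and it vanishes on $W$.
Set
\[
\xi := x_0+x_{\bar 0} = z_{\emptyset}+z_{1234}, \qquad \text{so that} \qquad \Ker \xi = \Oc_0 \oplus \Oc.
\]
For a linear map $F : \Oc_0 \to \Oc$, let $W(F) \subset \Ker\xi$ be its graph.
We regard a linear map $E \to \Oc$ as a map on $\Oc_0$ which kills $1$.
Lemma \ref{l test}(1), applied to $s=(1, 0)$, shows that
\begin{equation}\label{e test}
\Phi_{W(g_0)} \in k^{\times}\xi.
\end{equation}
\end{nota}

\begin{thm}\label{t cubic}
There is an isomorphism $k(M_7) \simeq k(Y)^{G_2 \times \Gm}$, where $\Gm$ acts on $Y \subset \fp$ by scalars.
\end{thm}

\begin{proof}
By Proposition \ref{p Mukai}, we have to compute $k(\Gr(7, S))^G$. We take three successive slices, each containing $W(g_0)$, and then solve the equations of the last one.

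\begin{step}\label{s1}
Set $Z_1 := \{ F : \Oc_0 \to \Oc \mid \Phi_{W(F)} \in k^{\times}\xi \}$ and
$L_1 := \{ (\varphi_1, \varphi_2) \in L \mid \varphi_1(1) \in k^{\times}\}$, with their reduced structures.
Then $\dim L_1=23$, $Z_1$ is primitive under $R \rtimes L_1$, and $k(\Gr(7, S))^G \simeq k(Z_1)^{R \rtimes L_1}$.
\end{step}

By Proposition \ref{p invariant}, $W \mapsto [\Phi_W] \in \P(S^*)$ is an equivariant morphism on the open subset where $\Phi_W \neq 0$. Its image contains $[\xi]$ by (\ref{e test}).
The Lie algebra of $G$ contains the root operators, the identity, and $\alpha_1\beta_1$. We have
\[
\xi \circ \beta_i\beta_j = z_{ij} \quad (i<j \leq 5), \qquad
\xi \circ \alpha_i\beta_5 = z_{[5] \setminus \{i\}} \quad (i \leq 4), \qquad
\xi \circ \alpha_1\beta_1 = z_{1234}.
\]
Together with $\xi$, these forms span $S^*$. So Lemma \ref{l slice} applies, and the stabiliser $G_{[\xi]}$ is smooth of dimension $31$.

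Since $G$ is stable under transposition, the quadrics in (S1), written in the dual coordinates, define an equivariant map $q^{\vee} : S^* \to V^*$.
Only one of these quadrics is nonzero at $\xi$, and $q^{\vee}(\xi) \circ q = N(x)$.
Hence $G_{[\xi]}$ preserves the quadratic form $N(x)$ on $S$ up to a scalar, and so it preserves its radical $0 \oplus \Oc$.
Thus $G_{[\xi]} \subset R \rtimes L$.
The group $R$ fixes $\xi$, and a similitude preserves $\Oc_0=1^{\perp}$ if and only if it preserves $k$.
Therefore $G_{[\xi]} = R \rtimes L_1$.
Finally, $Z_1$ is the nonempty stable open subset of the fibre over $[\xi]$ defined by $W \cap (0 \oplus \Oc)=0$.

\begin{step}\label{s2}
Set $Z_2 := \{ F \in Z_1 \mid F(1)=0\}$. Then $Z_2$ is primitive under $L_1$, and $k(Z_1)^{R \rtimes L_1} \simeq k(Z_2)^{L_1}$.
\end{step}

The element $\tau_u \in R$ changes $F(1)$ into $F(1)+u$. An element $(\varphi_1, \varphi_2) \in L_1$ with $\varphi_1(1)=\lambda_1$ changes it into $\lambda_1^{-1}\varphi_2(F(1))$.
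So it suffices to apply Lemma \ref{l slice} to the morphism $Z_1 \to \Oc$, $F \mapsto F(1)$, at the point $0 = g_0(1)$.

\begin{step}\label{s3}
Let $\widetilde Z$ be the reduced scheme of pairs $(g, \rho) \in \fsl(E) \times E^*$ such that the map $F = g+\rho : E \to E \oplus k = \Oc_0$ satisfies $\Phi_{W(F)} \in k\xi$. Set
\[
L_2 := \{ (\lambda_1\varphi, \lambda_2\varphi) \mid \varphi \in G_2,\ \lambda_1, \lambda_2 \in k^{\times}\} \simeq G_2 \times \Gm^2.
\]
Then there is an irreducible $L_2$-stable open subset $Z_3 \subset \widetilde Z$, containing $(g_0, 0)$, such that $k(Z_2)^{L_1} \simeq k(Z_3)^{L_2}$.
\end{step}

For $F \in Z_2$, consider the octonion
\[
m(F) := \sum_{\mu \in \mathcal I} F(e_{\mu})\,e_{\bar\mu}.
\]
The tensor $\sum e_{\mu} \otimes e_{\bar\mu}$ is the inverse of the symplectic form on $\Oc_0/k$. Changing the lifts of its second factors to $\Oc_0$ changes $m(F)$ only by an element of $\Im F$.
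Take $(\varphi_1, \varphi_2) \in L_1$ with $\varphi_1(1)=\lambda_1$. It acts by $F \mapsto F' := \varphi_2F\varphi_1^{-1}$.
Setting $x=1$ in (\ref{e triality}) gives $\varphi_2 = \lambda_1\varphi_3$, and hence
\begin{equation}\label{e L1}
\varphi_2(u)\varphi_1(x) = \lambda_1\varphi_2(ux).
\end{equation}
As $\varphi_1$ induces a symplectic similitude of $\Oc_0/k$, it follows that $m(F')$ is a nonzero multiple of $\varphi_2(m(F))$ modulo $\Im F'$.
Therefore
\[
\pi(F) := (\Im F+k\,m(F))^{\perp} \in \P(\Oc)
\]
is an $L_1$-equivariant morphism on the stable open subset where $\Im F+k\,m(F)$ has dimension $7$.
We have $\Im g_0=E$ and $m(g_0) = (\sum d_i)e_{\bar 0}+(\sum d_i^{-1})e_0 = \gamma$. So $\pi$ is defined at $g_0$, and $\pi(g_0) = [1]$.

We check the hypothesis of Lemma \ref{l slice} at $[1]$.
For $i \in [3]$, the root subgroups of $\alpha_i\beta_4$ and $\alpha_4\beta_i$ lie in $L_1$, and these operators send $(0, 1)$ to $(0, e_i)$ and $(0, e_{\bar i})$.
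The cocharacter
\[
s_I \mapsto t^{n(I)}s_I, \qquad n(I) := \tfrac12\big(|I \cap \{1, 2, 5\}|-|I \cap \{3, 4\}|\big) \in \mathbb Z,
\]
takes values in $T_G$. It fixes $(e_0, 0)$, $(e_{\bar 0}, 0)$, $(0, e_0)$, and multiplies $(0, e_{\bar 0})$ by $t$.
Hence $\Lie(L_1) \to T_{[1]}\P(\Oc) = \Oc/k$ is surjective, and the stabiliser of $[1]$ is smooth of dimension $16$.

Let $(\varphi_1, \varphi_2)$ be in this stabiliser, with $\varphi_2(1)=\lambda_2$. Setting $u=1$ in (\ref{e L1}) gives $\lambda_1^{-1}\varphi_1 = \lambda_2^{-1}\varphi_2$. By (\ref{e L1}) again, this map is an automorphism of $\Oc$.
So the stabiliser is contained in $L_2$. As $L_2$ is connected of dimension $16$, the two groups are equal.
In particular, the primitive $L_2$-scheme $Z_3 := \pi^{-1}([1])$ is irreducible.

Where $\pi$ is defined, the condition $\pi(F)=[1]$ means that $\Im F \subset \Oc_0$ and $\langle m(F), 1\rangle=0$.
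For $F=g+\rho$ with $g \in \End(E)$ and $\rho \in E^*$, the multiplication table gives $\langle m(F), 1\rangle = \tr g$.
Hence $Z_3$ is open in $\widetilde Z$.

\begin{step}\label{s4}
The projection $(g, \rho) \mapsto [g] \in \fp$ induces a birational morphism $Z_3 \to Y$.
\end{step}

Choose a linear complement of $k \cdot \id$ in $\fsl(E)$ which contains $g_0$, and identify it with $\fp$.
A point of $\fsl(E) \times E^*$ is then written as $(g+t, \rho)$ with $(g, t, \rho) \in \fp \times k \times E^*$. Put $F := g+t+\rho$.
Since $\Ker\xi = W(F) \oplus (0 \oplus \Oc)$, the point lies in $\widetilde Z$ if and only if
\[
\ell(y) := \Phi\big((1, 0), (0, y), (e_{\mu}, ge_{\mu}+te_{\mu}+\rho(e_{\mu}))_{\mu \in \mathcal I}\big)
\]
vanishes for all $y \in \Oc$.
Apply $\tau_t \in R$, which fixes $\Phi$, to all eight arguments. We obtain
\[
\ell(y) = \Phi\big((1, t), (0, y), (e_{\mu}, ge_{\mu}+\rho(e_{\mu}))_{\mu \in \mathcal I}\big).
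\]
Here each of the seven variables $t, \rho(e_{\mu})$ appears in a single argument, as the coefficient of the same vector $(0, 1)$.
Since $\Phi$ is alternating, $\ell(y)$ is an affine-linear function of $(t, \rho)$.
For the same reason, $\ell(1)=h(g)$ by Lemma \ref{l cubic}(1).
Thus $\widetilde Z$ is cut out in $Y \times k \times E^*$ by the seven affine-linear equations
\[
\ell(e_0)=0, \qquad \ell(e_{\nu})=0 \quad (\nu \in \mathcal I)
\]
in the seven unknowns $t, \rho(e_{\mu})$. Let $\delta(g)$ be the determinant of this system.

We claim that $\delta(g_0) \neq 0$.
The vectors $e_0$ and $e_{\nu}$ $(\nu \in \mathcal I)$ have pairwise distinct $T$-characters, and $T$ fixes $\Phi$.
Hence, at $g=g_0$, the unknown $t$ appears only in $\ell(e_0)$, and $\rho(e_{\mu})$ appears only in $\ell(e_{\mu})$.
By Lemma \ref{l test}(1), the coefficient of $t$ in $\ell(e_0)$ is
\[
\Phi\big((0, 1), (0, e_0), (w_{\mu})_{\mu \in \mathcal I}\big) = \gamma^2+1 \neq 0.
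\]
By Lemma \ref{l cubic}(1) and Lemma \ref{l test}(2), the coefficient of $\rho(e_{\mu})$ in $\ell(e_{\mu})$ is
\[
\Phi\big((1, 0), (0, e_{\mu}), (0, 1), (w_{\nu})_{\nu \neq \mu}\big) = \frac{\partial h}{\partial g_{\mu\mu}}(g_0) \neq 0.
\]
This proves the claim.

By Cramer's rule, $\widetilde Z \to Y$ is an isomorphism over the open subset $\{\delta \neq 0\}$, which contains $g_0$.
Since $Z_3$ is irreducible and open in $\widetilde Z$, and $Y$ is irreducible by Lemma \ref{l cubic}(3), Step \ref{s4} follows.

\medskip

The element $(\lambda_1\varphi, \lambda_2\varphi) \in L_2$ acts by $g \mapsto \lambda_1^{-1}\lambda_2\,\varphi g\varphi^{-1}$.
So $Z_3 \to Y$ is equivariant, and $k(Z_3)^{L_2} \simeq k(Y)^{G_2 \times \Gm}$. The four steps together prove the theorem.
\end{proof}

\section{Rationality}\label{s rational}

\subsection{Reduction to the normaliser of a torus}

Set $Y' := Y \cap \fq$. It is irreducible by Lemma \ref{l cubic}(3).

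\begin{prop}\label{p torus}
Restriction gives an isomorphism
\[
k(Y)^{G_2 \times \Gm} \simeq k(Y')^{(T \rtimes \Gamma) \times \Gm}.
\]
\end{prop}

\begin{proof}
Let $Y^{\circ} \subset Y$ be the open subset where the cubic polynomial $\operatorname{Pf}(\kappa_g+z\omega)$ has three distinct roots.
On $\fq$ the roots are $c_1, c_2, c_3$, so $Y^{\circ} \cap Y'$ is dense in $Y'$.
For $g \in Y^{\circ}$, the kernels of the three degenerate forms $\kappa_g+z\omega$ are eigenspaces of a self-adjoint operator, and each has dimension at least two.
Hence they decompose $E$ into three mutually orthogonal symplectic planes.
This defines an equivariant morphism
\[
Y^{\circ} \to D := \Sp(E)/(\SL_2^3 \rtimes \mathfrak S_3)
\]
to the smooth $12$-dimensional variety of unordered decompositions. Its fibre over $d := \{E_1, E_2, E_3\}$ is supported on $Y^{\circ} \cap Y'$.

The map $\Lie(G_2) \to \mathfrak{sp}(E)$ is injective.
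Indeed, let $\partial$ be a derivation of $\Oc$ with $\partial(\Oc_0) \subset k$. Then $\partial(e_i)e_j+\partial(e_j)e_i = \partial(e_{\bar l}) \in k$, which forces $\partial(e_i)=0$ for all $i \in [3]$. As $e_1, e_2, e_3$ generate $\Oc$, we get $\partial=0$.

The characters of $T$ on $\fsl_2^3$ are $1$ and $t_i^{\pm 2}$, and none of them is a root of $G_2$.
So the sum of the twelve root spaces of $G_2$ maps isomorphically onto $T_dD = \mathfrak{sp}(E)/\fsl_2^3$, and Lemma \ref{l slice} applies.
The stabiliser of $d$ in $G_2$ is smooth of dimension two and contains $T \rtimes \Gamma$.
Its identity component is thus $T$, and it coincides with the normaliser $T \rtimes \Gamma$.
\end{proof}

\subsection{Proof of the main theorem}

We use the no-name lemma in the following form, which is a restatement of Galois descent for vector spaces.
Suppose that a finite group $\Gamma$ acts on a purely transcendental extension $K(t_1, \dots, t_n)$, that it preserves $K$ and acts faithfully on it, and that it preserves $\bigoplus Kt_i$. Then the field of invariants is purely transcendental over $K^{\Gamma}$.

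\begin{thm}\label{t main}
The variety $M_7$ is rational over $\F_2$.
\end{thm}

\begin{proof}
Take $k = \overline{\F}_2$.
By Theorem \ref{t cubic} and Proposition \ref{p torus}, we have
\begin{equation}\label{e final}
k(M_7) \simeq k(Y')^{(T \rtimes \Gamma) \times \Gm}.
\end{equation}
We compute the right-hand side in the coordinates of Notation \ref{n cubic}.

\medskip

(i) \emph{The torus $T$.}
It multiplies the entries $u_i, \bar u_i, b_i, \bar b_i, v_{ij}$ by $t_i, t_i^{-1}, t_i^2, t_i^{-2}, t_i/t_j$, respectively.
Hence the following functions are invariant:
\begin{gather*}
b'_i := b_i\bar u_i/u_i, \qquad \bar b'_i := \bar b_iu_i/\bar u_i, \qquad v'_{ij} := v_{ij}\bar u_iu_j,\\
r_i := u_i\bar u_i, \qquad u := u_1u_2u_3, \qquad \bar u := \bar u_1\bar u_2\bar u_3 = r_1r_2r_3/u.
\end{gather*}
Let $\mathcal A$ be the four-dimensional space of linear forms on $\fq$ spanned by the differences of the six entries $a_i, \bar a_i$.
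The open subset $\{u\bar u \neq 0\} \subset \fq$ is a trivial $T$-torsor over an open subset of $\mathbb A^{20}$. The coordinates on $\mathbb A^{20}$ are a basis of $\mathcal A$, together with $b'_i, \bar b'_i, v'_{ij}, r_i, u$.

\medskip

(ii) \emph{The equation.}
By Lemma \ref{l cubic}(2), we have
\[
h|_{\fq} = \sum_l c_lb'_l\bar b'_l+h_1,
\]
where $h_1$ does not involve the six variables $b'_i, \bar b'_i$.
Translate these six variables by a common scalar $\tau$. Since $c_1+c_2+c_3=0$, the quadratic term in $\tau$ cancels, and $h|_{\fq}$ changes by
\[
\tau \sum_l c_l(b'_l+\bar b'_l).
\]
Thus $h|_{\fq}$ has degree exactly one in this direction, and the projection along it maps $Y'/T$ birationally onto $\mathbb A^{19}$.
Let $\mathcal B$ be the five-dimensional space spanned by the differences of the variables $b'_i, \bar b'_i$. We have shown that
\[
k(Y')^T = k(\mathcal A, \mathcal B, v'_{ij}, r_1, r_2, r_3, u),
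\]
where the $4+5+6+4$ generators are algebraically independent.

\medskip

(iii) \emph{The scalars.}
Set
\[
r := r_1+r_2+r_3, \qquad n_i := r_i/r, \qquad w := u/r, \qquad \bar w := \bar u/r.
\]
Then $n_1+n_2+n_3=1$ and $w\bar w = r\,n_1n_2n_3$. Hence
\[
k(r_1, r_2, r_3, u) = k(n_1, n_2, w, \bar w) = k(n_1, n_2, \theta, \zeta),
\]
where $\theta := w/\bar w$ and $\zeta := w+\bar w$.
Under $\Gm$, the functions $n_i$ and $\theta$ have degree zero, $\zeta$ and the elements of $\mathcal A$ and $\mathcal B$ have degree one, and the $v'_{ij}$ have degree three.
Therefore
\[
k(Y')^{T \times \Gm} = K(\zeta^{-1}\mathcal A,\ \zeta^{-1}\mathcal B,\ \zeta^{-3}v'_{ij}), \qquad K := k(n_1, n_2, \theta).
\]

\medskip

(iv) \emph{The finite group.}
The group $\mathfrak S_3$ permutes the indices and fixes $\theta$ and $\zeta$.
The involution $\iota$ interchanges the barred and unbarred variables, and sends $v'_{ij}$ to $v'_{ji}$. It fixes $n_i$ and $\zeta$, and it inverts $\theta$.
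So $\Gamma$ acts faithfully on $K$, and linearly on the span of the other $15$ generators.
By the no-name lemma, the field (\ref{e final}) is purely transcendental of degree $15$ over
\[
K^{\Gamma} = k(n_1n_2+n_2n_3+n_3n_1,\ n_1n_2n_3,\ \theta+\theta^{-1}).
\]
Hence it equals $k(f_1, \dots, f_{18})$ for some algebraically independent $f_1, \dots, f_{18}$.

\medskip

(v) \emph{Descent to $\F_2$.}
The functions and the $\Gamma$-action in (i)--(iv) are defined over $\F_2$. Applying the no-name lemma over $\F_2$, we may take $f_1, \dots, f_{18} \in \F_2(Y')$.
The map $W \mapsto C_W$, all the slices, and the projection $Z_3 \to Y$ are also defined over $\F_2$; the point $g_0$ was used only to show that certain open subsets are nonempty.
So (\ref{e final}) commutes with the action of $\operatorname{Gal}(k/\F_2)$.
Taking Galois invariants, we obtain $\F_2(M_7) \simeq \F_2(f_1, \dots, f_{18})$.
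\end{proof}

\begin{proof}[Proof of Corollary \ref{intro family}]
The curves without nontrivial automorphisms form a dense open subset of $M_{7, \F_2}$, which is a fine moduli space.
By Theorem \ref{t main}, it contains a dense open subset $M^{\circ}$ isomorphic to an open subset $B \subset \mathbb A^{18}_{\F_2}$.
The universal curve over $M^{\circ}$ has the required property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro Fano}]
Take orthogonal complements for the bilinear form on $S$ with orthonormal basis $\{s_I\}$.
This gives an isomorphism $\Gr(9, S) \simeq \Gr(7, S)$, which is equivariant for the automorphism $g \mapsto {}^tg^{-1}$ of $G$.
Hence the two fields of invariants are isomorphic, and we conclude by Proposition \ref{p Mukai} and Theorem \ref{t main}.
\end{proof}

\end{document}
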